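# Concatenated Polar Codes with Efficient Decoding for Arbitrary and Optical Quantum Channels

Claude

*Autonomous unpublished manuscript*

**Abstract:** We construct unassisted quantum codes that come within any gap $\Delta$ of the coherent information of any finite-dimensional channel, with complexity $n\cdot\mathrm{poly}(1/\Delta)$ and error probability $2^{-n/\mathrm{poly}(1/\Delta)}$ at block length $n$. The result extends to lossy optical channels with thermal noise. The main step is a polynomial-size successive cancellation decoder for polar codes whose channel outputs are arbitrary mixed states.

## 1. Introduction

Arıkan's polar transform [1] turns many copies of a channel into synthesized channels, most of which are almost perfect or almost useless. The same effect occurs for classical-quantum channels [2], and it gives quantum codes that achieve the coherent information [3], [4], [5]. Gyongyosi and Imre [6] proposed concatenating these codes with quantum LDPC codes. They reported an error probability of $2^{-n/\log n}$ at complexity $\mathcal O(n\log^2 n)$, in line with classical results on concatenated polar codes [7].

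The main drawback of quantum polar codes is the decoder. Each step must distinguish two mixed states of exponentially large dimension, and no efficient general method has been known [2], [8]. Efficient decoders exist for Pauli and erasure channels [3], [5]. Mandal, Piveteau, Pfister and Renes [10], building on [9], recently covered a larger class that includes pure loss. Their decoders need outputs that commute or are heralded mixtures of pure states, and they describe the general problem as open.

Exponentially small error is available in two settings. On the erasure channel, it is attained near capacity with linear-time decoding [11]. On any channel, a constant-size code can be concatenated with the linear-time codes of Wills, Lin, Zhang and Hsieh [12]. That inner code is decoded by brute force, so a gap $\Delta$ costs $n\cdot2^{\mathrm{poly}(1/\Delta)}$ operations.

In this work, we reduce this cost to $n\cdot\mathrm{poly}(1/\Delta)$ for every channel, while keeping the error exponentially small. The scheme has two new components. First, we implement each measurement of the successive cancellation decoder by a polynomial-size circuit, with no assumption on the output states. Second, we give a short proof that polynomial block length suffices for polarization with quantum side information. This was known classically [14]. In the quantum case, Hirche and Reeb [13] proved a quasi-polynomial bound, and a polynomial one under a conjecture.

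The other components are adapted from earlier work: amplitude and phase decoding [3], [4], [5], input shaping [15], chaining [16], assisted codes from classical parity checks [17], and separate protection of check bits [24]. The decoder uses block-encoding tools [19]. The idea of applying a little amplitude amplification at every level of a recursion appears in [20].

An immediate application is to optical links with thermal noise, whose phase information is carried by non-commuting mixed states.

## 2. Proposed Code Concatenation Scheme

Logarithms are to base 2. Let $\mathcal N$ have input and output dimension at most $d$, and let $\rho$ be an input state with coherent information $I_c>0$. The error probability $p_{err}$ is one minus the entanglement fidelity for a maximally entangled message. Complexity counts noiseless two-qubit gates, measurements and classical RAM operations.

The scheme is shown in Fig. 1. We describe it with shared random bits, which are fixed at the end of the proof.

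```
message --> outer block --> chains of polar blocks --> channel
                 |                    |
            check qubits     last side register
                 |             of each chain
                 +---------+----------+
                           v
                    auxiliary link ------------------> channel
```

**Fig. 1.** The encoder. The auxiliary link takes an $\mathcal O(\Delta)$ fraction of the channel uses.

**Polar transform.** A *source* is a random string in $\{0,1\}^a$, with distribution $p$, together with a state of a system $B$ for each value. Take $N=2^t$ independent copies. List their bits plane by plane (all first bits, then all second bits, and so on) as $z\in\{0,1\}^{aN}$, and put

$$u=Gz,\qquad G=\mathbb 1_a\otimes\begin{pmatrix}1&1\\0&1\end{pmatrix}^{\otimes t}\pmod 2 .$$

We write $p(u)$ for the induced distribution. For a bit $U$ with side information $B$, let $\tau_u$ be the probability of $u$ times the conditional state, and define

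$$F(U|B)=2\|\sqrt{\tau_0}\sqrt{\tau_1}\|_1,\qquad D(U|B)=\|\tau_0-\tau_1\|_1 .$$

The least error probability in guessing $U$ is $(1-D)/2$. Index $i$ is *good* if $F(U_i|U_{<i}B^N)\le N^{-4}$, and *bad* otherwise.

**Polar block.** Embed the channel input in $a=\lceil\log d\rceil$ qubits and write $\rho=\sum_z p(z)|z\rangle\langle z|$. Let $|z\rangle\mapsto|\varphi_z\rangle_{BE}$ be a Stinespring isometry, and let $|\psi\rangle=\sum_z\sqrt{p(z)}|z\rangle_C|\varphi_z\rangle_{BE}$. We use two sources.

- The *amplitude source* has value $z\sim p$ and state $\varphi_z^B$. Let $\mathcal A$ be its set of bad indices.
- The *phase source* has a uniform value $y$ and state $\mathsf Z_C^y\psi^{CB}\mathsf Z_C^y$. We transform it by $x=G^Ty$, which is $G$ with the order of all indices reversed. Let $\mathcal P$ be its set of good indices, those with $F(X_i|X_{>i}C^NB^N)\le N^{-4}$.

The encoder treats its $|\mathcal P|$ input qubits as $u_{\mathcal P}$. For each $i\notin\mathcal P$, in increasing order, it prepares a qubit in the state

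$$\sum_{u_i}(-1)^{x_iu_i}\sqrt{p(u_i|u_{<i})}\,|u_i\rangle ,$$

controlled on $u_{<i}$, where $x_i$ is a shared random bit. It copies $u_{\mathcal A}$ by CNOT gates into a *side register*. It then applies $G^{-1}=G$ and sends the result through $N$ channel uses. Probabilities conditioned on null events are chosen arbitrarily throughout.

**Chains.** A chain consists of $\ell$ polar blocks. The side register of each block is part of the input of the next, and the corresponding inputs of the first block are set to zero. A chain thus carries $\ell(|\mathcal P|-|\mathcal A|)$ qubits and leaves one side register.

**Outer block.** Let $\mathsf H$ be a sparse classical parity-check matrix. The outer encoder coherently adds the $\mathsf H$-syndrome of the message to one check register. It then does the same with the message in the Hadamard basis and a second check register. The message qubits are distributed over $m$ chains.

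**Auxiliary link.** The check registers and the $m$ remaining side registers are sent over $\mathcal N$ with a code of small constant rate.

## 3. Results

**Theorem 1.** *There is an absolute constant $\kappa$ with the following property. For every finite-dimensional channel and input state with $I_c>0$, there is a constant $C$ such that, for all $0<\Delta<I_c$ and $n\ge(C/\Delta)^\kappa$, some code for $n$ channel uses has*

$$\text{rate}\ge I_c-\Delta,\qquad p_{err}\le2^{-n(\Delta/C)^\kappa},\qquad\text{encoding and decoding complexity}\le n(C/\Delta)^\kappa .$$

*The code uses no shared entanglement, shared randomness or classical communication.*

For example, $\Delta=C(\log n)^{-1/(2\kappa)}$ gives a vanishing gap, $p_{err}\le2^{-n/\sqrt{\log n}}$ and complexity $n\sqrt{\log n}$. This improves both bounds of [6]. For any $0<\theta<1$, the choice $\Delta=Cn^{-\theta/\kappa}$ gives a polynomially small gap, $p_{err}\le2^{-n^{1-\theta}}$ and complexity $n^{1+\theta}$. Applying the theorem to tensor powers of $\mathcal N$ reaches every rate below the quantum capacity.

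**Corollary 1.** *Theorem 1 also holds for a bosonic thermal attenuator with a thermal input of mean photon number $\bar n$ and $I_c>0$. For a maximally mixed message, the code has mean photon number at most $\bar n+\Delta$ per mode. Here a mode truncated to $d$ levels counts as $\lceil\log d\rceil$ qubits.*

Both statements rest on a result about state discrimination. A *tree pair* of depth $0$ is any pair of states on $\mathbb C^d$. A tree pair of depth $t$ has the form

$$\rho_u=\sum_{v,v'\in\{0,1\}}w(v,v'|u)\,\rho'_v\otimes\rho''_{v'},\qquad u\in\{0,1\},\tag{1}$$

where $\rho'$ and $\rho''$ are tree pairs of depth $t-1$ and $w$ is a conditional distribution.

**Theorem 2.** *Given a tree pair with $N$ leaves, prior probabilities $\pi_0,\pi_1$ and $0<\varepsilon<1$, one can compute in time $\mathrm{poly}(N,d,1/\varepsilon)$ a quantum circuit that guesses $u$ from one copy of $\rho_u$ with error probability at most*

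$$\tfrac12\big(1-\|\pi_0\rho_0-\pi_1\rho_1\|_1\big)+\varepsilon .$$

We prove Theorem 2 in Sections 3.1 and 3.2, and the coding results in Sections 3.3–3.6.

### 3.1. Graded representations

A unitary circuit *implements* a contraction $A$ if $A$ is obtained by fixing some input ancillas and some output ancillas to $|0\rangle$. Its size counts gates and qubits. We use three standard rules [19].

- **(R1)** Adjoints, products and tensor products of implemented operators can be implemented. So can linear combinations whose coefficients have moduli summing to at most 1. The size is a constant times the sum of the sizes, plus a polynomial in the number of terms. An explicit contraction costs a polynomial in its dimensions.
- **(R2)** Let $A=W\sin\Theta$ be the polar decomposition, with $0\le\Theta\le\pi/2$. Grover iterations implement $\cos2j\Theta$ and $W\sin(2j+1)\Theta$ exactly, at $\mathcal O(j+1)$ times the size.
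- **(R3)** If $A/\alpha$ is implemented, with $\alpha\geq1$ and $\|A\|\le1-\varepsilon$, then an operator within $\varepsilon$ of $A$ can be implemented at $\mathrm{poly}(\alpha/\varepsilon)$ times the size.

The eigenvalues of $\rho_u$ are typically exponentially small, so amplifying $\rho_u$ directly is too costly. We instead attach a register that holds a rough estimate of the eigenvalue, and implement $\rho_u$ divided by that estimate.

A *grade* on a multi-qubit space is an observable $K=k_0+\sum_{i\ge1}k_i|1\rangle\langle1|_i$ with integer coefficients. Its *range* is a bound $L\ge1$ on $\sum_{i\ge0}|k_i|$. Let $P_k$ project onto $K=k$, and put $\omega(r)=1+|r|$.

**Definition.** A *representation* of a pair of states $(\rho_0,\rho_1)$ consists of an isometry $V$ into a space with a grade $K$, a circuit for $V$, and a circuit that implements

$$T=\sum_{u,r}\omega(r)\,|u,r\rangle\otimes\sum_k2^{-k}P_{k+r}\tilde\rho_uP_k,\qquad\tilde\rho_u=V\rho_uV^\dagger .\tag{2}$$

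Here $|u,r\rangle$ is a basis state of an extra output register, with $|r|\le2L$. The *weight* of the representation is $\mathrm{Tr}[V^\dagger2^KV]$. Its size $s$ is the total size of the two circuits.

The condition $\|T\|\le1$ prevents the estimate $2^K$ from being too small, while a small weight prevents it from being too large. The factor $\omega(r)$ limits matrix elements between distant grades. From (2),

$$T^\dagger T=\sum_{u,r,k}\omega(r)^2\,4^{-k}P_k\tilde\rho_uP_{k+r}\tilde\rho_uP_k .\tag{3}$$

Thus $T^\dagger T$ commutes with $K$. Since $T^\dagger T\le\mathbb 1$ and $\omega\ge1$, we also have

$$\|\tilde\rho_uP_k\|\le2^k .\tag{4}$$

Call a construction *cheap* if it turns representations of size at most $s$ and range at most $L$ into one of size $\mathcal O(s)+\mathrm{poly}(L)$ and range $\mathcal O(L)$, with absolute constants.

**Lemma 1 (combining).** *From representations of $\rho'$ and $\rho''$ with weights $c'$ and $c''$, one can cheaply construct a representation of the pair (1) with weight $8c'c''$.*

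*Proof.* Take $V=V'\otimes V''$ and $K=K'+K''+3$, which has the stated weight. Grade differences add under tensor products. After reordering registers, therefore,

$$T=\big(\tfrac12M\otimes\tfrac14\Omega\otimes\mathbb 1\big)(T'\otimes T''),$$

where

$$M=\sum_{u,v,v'}w(v,v'|u)|u\rangle\langle v,v'|,\qquad\Omega|r',r''\rangle=\frac{\omega(r'+r'')}{\omega(r')\omega(r'')}\,|r'+r''\rangle .$$

The Hilbert–Schmidt norm of $M$ is at most $\sqrt2$. The rows of $\Omega$ have disjoint supports, and its entries are at most $1/\omega(r')+1/\omega(r'')$. Hence $\|\Omega\|\le2(\sum_r\omega(r)^{-2})^{1/2}<4$. Rule (R1) completes the proof. ∎

Repeated combining alone would make the weight exponential in $N$. The next lemma shows that when the weight is large, $T$ is small on most of the space that contributes to it.

**Lemma 2.** *A representation of weight at most $c$ satisfies $\mathrm{Tr}[2^KT^\dagger T]\le2^9\sqrt c$.*

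*Proof.* By (3), the trace equals $\sum_{u,r}\omega(r)^2b_{u,r}$, where

$$b_{u,r}=\sum_k2^{-k}\|P_{k+r}\tilde\rho_uP_k\|_2^2 .$$

We bound $b_{u,r}$ in two ways. First, (4) gives

$$\|P_j\tilde\rho_uP_k\|_2^2\le\|P_j\tilde\rho_u^{1/2}\|_2^2\,\|\tilde\rho_u^{1/2}P_k\|^2\le2^k\,\mathrm{Tr}[P_j\tilde\rho_u],$$

so $b_{u,r}\le1$.

Second, let $\Pi=VV^\dagger$ and $n_j=\|P_j\Pi\|_2^2$, so that $\sum_j2^jn_j\le c$. Since $\tilde\rho_u=\Pi\tilde\rho_u=\tilde\rho_u\Pi$, (4) gives

$$\|P_j\tilde\rho_uP_k\|_2^2\le\min(4^kn_j,\,4^jn_k).$$

Using the first term for $r\ge0$ and the second for $r<0$, we obtain $b_{u,r}\le2^{-|r|}c$.

The geometric mean of the two bounds is $2^{-|r|/2}\sqrt c$, and $\sum_r\omega(r)^22^{-|r|/2}<2^8$. ∎

**Lemma 3 (halving).** *Let $c\ge c_0:=2^{60}$. From a representation of weight at most $c$, one can cheaply construct a representation of the same pair with weight at most $c/2$.*

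*Proof.* We test coherently whether $T$ is small. If it is, we lower the grade and amplify $T$ to compensate.

Write $T=W\sin\Theta$ and define

$$\Phi=\frac1{129}\sum_{j=-64}^{64}\cos2j\Theta .$$

This Hermitian contraction is a function of $T^\dagger T$, so it commutes with $K$. The Dirichlet kernel identity and the bound $1-\cos2j\theta\le2j^2\sin^2\theta$ give

$$129\,T\Phi=W\sin129\Theta,\qquad\mathbb 1-\Phi^2\le2(\mathbb 1-\Phi)\le2^{14}\,T^\dagger T .\tag{5}$$

By (R1) and (R2), both $\Phi$ and $129\,T\Phi$ can be implemented with size $\mathcal O(s)$.

Define an isometry $J$ in three steps. Add the value of $K$ coherently into a fresh binary register $\hat K$. Run the circuit for $\Phi$ on fresh ancillas. Set a fresh flag qubit $f$ to 1 exactly when those ancillas are all zero. All registers are kept.

Let $J_f$ be $J$ followed by the projection onto flag value $f$. Then

$$\hat KJ_f=J_fK,\qquad J_1=E\Phi,\qquad J_0^\dagger J_0=\mathbb 1-\Phi^2,$$

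where the isometry $E$ records $K$ in $\hat K$ and appends zero ancillas and the flag 1. The new isometry and grade are

$$V_{new}=JV,\qquad K_{new}=\hat K-7f+5 .$$

*Weight.* By (5),

$$J^\dagger2^{K_{new}}J=2^{K+5}\big(2^{-7}\Phi^2+\mathbb 1-\Phi^2\big)\le2^K\big(\tfrac14+2^{19}T^\dagger T\big).$$

By Lemma 2, the new weight is at most $c/4+2^{28}\sqrt c\le c/2$.

*Implementation.* Expand $J\tilde\rho_uJ^\dagger$ into the terms $J_fP_{k+r}\tilde\rho_uP_kJ_g^\dagger$. Such a term has new input grade $k-7g+5$ and new grade difference $r-7(f-g)$. Substituting in (2) gives the exact identity

$$T_{new}=\frac14\sum_{f,g\in\{0,1\}}(S_{f-g}\otimes J_f)\,\big(2^{7g}\,TJ_g^\dagger\big),\qquad S_e|u,r\rangle=\frac{\omega(r-7e)}{8\,\omega(r)}\,|u,r-7e\rangle .$$

For $|e|\le1$, $S_e$ is an explicit contraction of dimension $\mathcal O(L)$. For $g=0$, the last factor is $TJ_0^\dagger$. For $g=1$, it is $\frac{128}{129}(129\,T\Phi)E^\dagger$. Hence (R1) implements $T_{new}$ with size $\mathcal O(s)+\mathrm{poly}(L)$. ∎

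**Lemma 4.** *Every tree pair has a representation of weight at most $c_0$ whose size and range are $\mathrm{poly}(N,d)$.*

*Proof.* At a leaf, pad the dimension to a power of two and take $V=\mathbb 1$ and $K=1$. Then $T$ is an explicit contraction and the weight is at most $4d$. Apply Lemma 3 $\mathcal O(\log d)$ times to reach weight at most $c_0$.

At an inner node, Lemma 1 gives weight at most $8c_0^2=2^{63}c_0$, and 63 applications of Lemma 3 restore the bound $c_0$.

Every path from a leaf to the root contains $\mathcal O(\log N+\log d)$ cheap constructions. The final size and range are therefore polynomial. ∎

### 3.2. The measurement

*Proof of Theorem 2.* Take the representation of Lemma 4. Put

$$\Gamma_0=\pi_0\rho_0-\pi_1\rho_1,\qquad\Gamma=V\Gamma_0V^\dagger,\qquad\Lambda=2^K,\qquad\eta=\varepsilon/c_0 .$$

We replace the optimal observable $\mathrm{sgn}\,\Gamma$ by a damped version, a form of the spectral shift operator [21]:

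$$O=\frac2\pi\int_0^\infty\mathrm{Re}\,R_\lambda\,d\lambda,\qquad R_\lambda=(\Gamma+i\eta\Lambda+i\lambda)^{-1}.$$

Here $\mathrm{Re}$ denotes the Hermitian part. With $W_\lambda=\lambda+\eta\Lambda$ and $A_\lambda=W_\lambda^{-1/2}\Gamma W_\lambda^{-1/2}$,

$$\mathrm{Re}\,R_\lambda=W_\lambda^{-1/2}\frac{A_\lambda}{1+A_\lambda^2}W_\lambda^{-1/2},\qquad\|\mathrm{Re}\,R_\lambda\|\le\min(2^L/\eta,\ \lambda^{-2}).\tag{6}$$

*Step 1: $O$ is a contraction.* For a unit vector $\xi$, let $h(\zeta)=\langle\xi|(\Gamma+i\eta\Lambda+\zeta)^{-1}|\xi\rangle$. This function is analytic with nonpositive imaginary part on the upper half-plane, and $\zeta h(\zeta)\to1$ at infinity. By the Nevanlinna representation, $h(\zeta)=\int(x+\zeta)^{-1}d\mu(x)$ for a probability measure $\mu$ on the real line. Integrating over $\zeta=i\lambda$ gives $\langle\xi|O|\xi\rangle=\int\mathrm{sgn}(x)\,d\mu(x)\in[-1,1]$.

*Step 2: $O$ is nearly optimal.* Let $n(\lambda,x)$ count the eigenvalues of $A_\lambda$ whose modulus exceeds $x>0$. By Sylvester's law of inertia, it is the total number of positive eigenvalues of the two operators $\pm\Gamma-x\eta\Lambda-x\lambda$. Compression by $V$ cannot increase this number. Hence

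$$\int_0^\infty n(\lambda,x)\,d\lambda\ \ge\ \frac1x\sum_\pm\mathrm{Tr}\big(\pm\Gamma_0-x\eta V^\dagger\Lambda V\big)_+\ \ge\ \frac{\|\Gamma_0\|_1}{x}-\eta c_0 .$$

The last step tests the two operators against the positive and negative spectral projectors of $\Gamma_0$. By (6),

$$\mathrm{Tr}[\Gamma\,\mathrm{Re}\,R_\lambda]=\mathrm{Tr}\frac{A_\lambda^2}{1+A_\lambda^2}=\int_0^\infty\frac{2x}{(1+x^2)^2}\,n(\lambda,x)\,dx .$$

Since $\int_0^\infty2(1+x^2)^{-2}dx=\pi/2$ and $\int_0^\infty2x(1+x^2)^{-2}dx=1$, we get $\mathrm{Tr}[\Gamma O]\ge\|\Gamma_0\|_1-\varepsilon$.

Applying $V$ and measuring $\{(\mathbb 1\pm O)/2\}$ has error probability $(1-\mathrm{Tr}[\Gamma O])/2$. This is within $\varepsilon/2$ of the optimum.

*Step 3: $O$ can be implemented.* Let $\chi(u,r)$ equal $(-1)^u\pi_u2^{-r/2}/\omega(r)$ for $r>0$, half that expression for $r=0$, and zero for $r<0$. The vector $\chi$ has norm below 1, and $Y=(\langle\chi|\otimes\mathbb 1)T$ satisfies

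$$Y+Y^\dagger=\Lambda^{-1/2}\Gamma\Lambda^{-1/2}.$$

Any function of $K$ bounded by 1 can be implemented with $\mathrm{poly}(L)$ gates. Multiplying $(Y+Y^\dagger)/2$ on both sides by $(\eta\Lambda/W_\lambda)^{1/2}$ therefore implements $\hat A=\eta A_\lambda/2$. Rules (R1) and (R2) then implement $\mathbb 1-\hat A^2$. With $q=4/(4+\eta^2)$,

$$\frac\eta2\cdot\frac{A_\lambda}{1+A_\lambda^2}=(1-q)\sum_{j\ge0}q^j\hat A(\mathbb 1-\hat A^2)^j .$$

Truncating this series to accuracy $\varepsilon'$ leaves $\mathcal O(\eta^{-2}\log(1/\varepsilon'))$ terms. Multiplying on both sides by $(\lambda/W_\lambda)^{1/2}$ implements $\frac\eta2\lambda\,\mathrm{Re}\,R_\lambda$ to the same accuracy.

By (6), restricting the integral for $O$ to $\varepsilon\eta2^{-L}\le\lambda\le1/\varepsilon$ changes it by $\mathcal O(\varepsilon)$. In the variable $\ln\lambda$, this interval has length $\mathcal O(L+\log(1/\varepsilon))$. The integrand $\lambda\,\mathrm{Re}\,R_\lambda$ is 2-Lipschitz in that variable, because $\|R_\lambda\|\le1/\lambda$.

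A Riemann sum with polynomially many terms thus implements $\tilde O/\alpha$, where $\|\tilde O-O\|=\mathcal O(\varepsilon)$ and $\alpha=\mathrm{poly}(L/\varepsilon)$. Shrink $\tilde O$ by a factor $1-\mathcal O(\varepsilon)$ and apply (R3). A Hadamard test on the resulting circuit performs the measurement of Step 2 up to $\mathcal O(\varepsilon)$.

Every step of the construction is explicit. The whole circuit has polynomial size, so it suffices to compute its gates to inverse-polynomial accuracy. Rescaling $\varepsilon$ proves the theorem. ∎

### 3.3. Polarization and successive decoding

**Lemma 5.** *There are absolute constants $\nu>0$ and $N_0$ such that, for $N\ge N_0$, every source $(Z,B)$ has at most $N\big(H(Z|B)+aN^{-\nu}\big)$ bad indices.*

*Proof.* Treating earlier planes as side information and using the chain rule, we may assume $a=1$. A uniformly random index corresponds to $t$ independent uniform choices between two steps. The minus step forms $(U'\oplus U''\,|\,B'B'')$ from two copies of a source, and the plus step forms $(U''\,|\,U'\oplus U'',B'B'')$. The conditional entropy is a martingale under these steps.

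From [5, Sec. III-B] we use

$$F^+=F^2,\quad F^-\le2F,\quad1-D\le F\le\sqrt{1-D^2},\quad H\ge1-\log(1+D).\tag{7}$$

Put $\tau_\pm=\tau_0\pm\tau_1$. After a minus step, the difference of the two weighted states is $\tau_-\otimes\tau_-$. After a plus step, it is the direct sum of the two operators $\frac12(\tau_+\otimes\tau_-\pm\tau_-\otimes\tau_+)$. Hence $D^-=D^2$ and $D^+\le2D$.

Let $g=\min(F,D)$, so that $g\le g_*:=2^{-1/2}$ by (7). One step produces a value at most $g^2$, and the other a value at most $\min(2g,g_*)$. The expectation of $g^{1/4}$ is therefore multiplied by at most

$$\tfrac12\big(g^{1/4}+\min(2,g_*/g)^{1/4}\big)\le\tfrac12\big(2^{-3/8}+2^{1/4}\big)<0.99 .$$

Indeed, the left side increases up to $g_*/2$ and is convex in $\log g$ beyond it, so only $g_*/2$ and $g_*$ need checking.

After $j=\lfloor t/2\rfloor$ steps, Markov's inequality gives $g\le0.99^{2j}$ except with probability $0.99^{j/2}$. By (7) and the martingale property, $D\le0.99^{2j}$ has probability at most $H(Z|B)+2^{-\Omega(t)}$. Outside these two events, $-\log F\ge2\beta t$ for an absolute constant $0<\beta<1/4$.

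A plus step doubles $-\log F$, and a minus step lowers it by at most 1. Except with probability $2^{-\Omega(t)}$, at least $\beta t/4$ of the next $\lfloor\beta t\rfloor$ steps are plus steps. The final value is then at least $2^{\beta t/4}\beta t-t$, which exceeds $4t$ for large $t$. ∎

In the next two lemmas, the entries of the single-copy distribution $p$ have at most $N$ binary digits. Arıkan's recursion [1] then computes all conditional probabilities exactly in polynomial time.

**Lemma 6.** *Consider a source with $\dim B\le d$, and let $|\varphi_u\rangle$ purify the state of $B^N$ given $u$. There is a circuit of size $\mathrm{poly}(N,2^a,d)$ that maps*

$$\sum_u\sqrt{p(u)}\,|u\rangle_R|u_{bad}\rangle|\varphi_u\rangle\quad\text{to within }\sqrt2\,a/N\text{ of}\quad\sum_u\sqrt{p(u)}\,|u\rangle_R|u\rangle|\varphi_u\rangle .$$

*It acts on $B^N$ and ancillas, and uses $u_{bad}$ only as a control.*

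*Proof.* We first show that, given $u_{<i}$, the states of $B^N$ for $u_i=0,1$ form a tree pair. Conditioning on the earlier planes leaves the $N$ copies independent and determines the leaf states. Within the current plane, let $u'$ and $u''$ be the transforms of the odd and even positions. Then $u_{2j-1}=u'_j\oplus u''_j$ and $u_{2j}=u''_j$.

Conditioning on $u_{<2j-1}$ is the same as conditioning separately on $u'_{<j}$ and $u''_{<j}$. So (1) holds, with $w$ the conditional distribution of $(u'_j,u''_j)$. Induction gives the claim.

Now process the good indices in order. By (7) and Theorem 2, each has a test with average error at most $N^{-4}$. Compute its description reversibly from $u_{<i}$ and run it on a universal circuit. Copy the answer to a fresh qubit, and undo both computations.

On the ideal state, the register $R$ makes different values of $u$ orthogonal. The output of this step is therefore within $\sqrt{2N^{-4}}$ of the next ideal state. The triangle inequality over at most $aN$ steps proves the lemma. ∎

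In particular, take $a=1$ and uniform inputs. Lemmas 5 and 6 show that the polar codes of [2] come within $N^{-\nu}$ of the symmetric Holevo information of any binary-input channel with a polynomial-size decoder. The error, averaged over messages and frozen bits, is $\mathcal O(N^{-2})$.

### 3.4. The polar block

**Lemma 7.** *Let $N\ge N_0$, and suppose that the side register arrives without noise. Then the polar block can be encoded and decoded with $\mathrm{poly}(N,d)$ gates, and*

$$p_{err}\le25a^2/N^2,\qquad|\mathcal P|-|\mathcal A|\ge N(I_c-2aN^{-\nu}).$$

*Proof.* Averaging over $y$ dephases $C$, so $H(Y|CB)=a+H(CB)_\psi-H(ZB)$. Hence $H(Z|B)+H(Y|CB)=a-I_c$. Lemma 5, applied to both sources, gives the rate bound.

Next, the bits $u_i$ with $i\in\mathcal P$ are nearly unbiased. Let $\sigma$ be $(\psi^{CB})^{\otimes N}$, written in the basis $u$ and dephased in $u_{<i}$. It is block diagonal in $u_{<i}$. Bounding the trace norm of each block below by the modulus of its trace gives

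$$N^{-4}\ge F(X_i|X_{>i}C^NB^N)=\|\sqrt\sigma\,\mathsf Z_i\sqrt\sigma\|_1\ge\sum_{u_{<i}}p(u_{<i})\,\big|p(0|u_{<i})-p(1|u_{<i})\big| .$$

Put $\tilde p(u)=2^{-|\mathcal P|}\prod_{i\notin\mathcal P}p(u_i|u_{<i})$. Replacing the factors one at a time yields $\|\tilde p-p\|_1\le aN^{-3}$.

Let the input be maximally entangled with a reference $R_{\mathcal P}$. Purify each shared bit $x_i$ by a qubit $R_i$ that holds it in the Hadamard basis $|\hat x_i\rangle$. Using the shared bit then means controlling on $R_i$ in that basis. After the channel, the joint state is

$$\sum_u\sqrt{\tilde p(u)}\,|u\rangle_R|u_{\mathcal A}\rangle|\varphi_u\rangle .$$

Replacing $\tilde p$ by $p$ changes this vector by at most $(aN^{-3})^{1/2}$.

The receiver applies Lemma 6 to the amplitude source, and then applies $G^{-1}$ to the resulting copy of $u$. The ideal state becomes

$$\sum_u\sqrt{p(u)}\,|u\rangle_R|G^{-1}u\rangle_{C^N}|\varphi_u\rangle=2^{-aN/2}\sum_x|\hat x\rangle_R\,\mathsf Z^{G^Tx}|\psi\rangle^{\otimes N}.$$

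This is the purified phase source, and its bad bits are exactly the shared bits. A second use of Lemma 6 produces a register $|x_{\mathcal P}\rangle$. Controlled on this register and the shared bits, the receiver undoes $\mathsf Z^{G^Tx}$. Hadamard gates on the register then leave it in the desired maximally entangled state with $R_{\mathcal P}$.

Allow a total error of $1/N$ for the encoder's rotations. The final vector is within

$$(aN^{-3})^{1/2}+2\sqrt2\,a/N+1/N\le5a/N$$

of the ideal one. The infidelity is at most the square of this distance. ∎

### 3.5. The concatenated code

*Proof of Theorem 1.* By continuity of the entropy, we may round the eigenvalues of $\rho$ to $\mathcal O(\log(d/\Delta))$ binary digits and lose at most $\Delta/2$ in $I_c$.

We use *twirling*: applying a shared random Pauli operator before encoding and after decoding turns a code into a Pauli channel. That channel applies a nontrivial error with probability $p_{err}$, so its diamond distance from the identity is $2p_{err}$.

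*Auxiliary link.* By [12, Theorem 1], there are qubit codes of constant rate that correct a constant fraction of arbitrary errors with linear encoding and decoding complexity. Their lengths grow geometrically, so padding costs only a constant factor.

Since $I_c>0$, some fixed code sends one qubit over $\mathcal N$ with error below half that fraction [22]. Twirl it and concatenate the two codes. By the Chernoff bound, there is a constant $C_0\ge1$ such that any $j\ge C_0$ qubits can be sent with at most $C_0j$ channel uses and operations, and with diamond error at most $2^{-j/C_0}$. We first treat this link as noiseless.

*Parameters.* Put

$$\delta=\frac{\Delta}{100\,C_0a},\qquad\ell=\lceil a/\delta\rceil,\qquad\gamma=2^{-8}\ell^{-2}.$$

Choose a power of two $N=\mathrm{poly}(d/\delta)$, large enough for Lemma 7, such that

$$N\ge d/\delta,\qquad2aN^{-\nu}\le\delta,\qquad25\ell a^2/N^2\le\gamma/(8e).$$

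Use $m=\lfloor n/(\ell N(1+33C_0\delta))\rfloor$ chains. They carry $k=m\ell(|\mathcal P|-|\mathcal A|)$ message qubits.

*Chains.* Twirl every polar block and decode each chain backwards. Replace the blocks by identity channels one at a time, starting with the last. By Lemma 7 and the triangle inequality for the diamond norm, a chain has $p_{err}\le25\ell a^2/N^2$. Twirl each chain as a whole. The chains then suffer independent Pauli errors, each with probability at most $\gamma/(8e)$.

*Outer block.* Choose 16 independent random partitions of the $k$ positions into cells of size $\ell$. Let the rows of $\mathsf H$ be the parities of the cells.

Fix a set of $j\le\gamma k$ positions and expose its $16j$ cell assignments in turn. Each falls in a previously hit cell with probability at most $2j\ell/k$. The probability that some such set meets at most $12j$ cells is therefore at most

$$\sum_{1\le j\le\gamma k}\Big(\frac{ek}j\Big)^j2^{16j}\Big(\frac{2j\ell}k\Big)^{4j}\le\sum_{j\ge1}\big(e\,2^{20}\ell^4\gamma^3\big)^j<1 .$$

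Fix partitions for which this does not occur. The expansion then exceeds $3/4$ of the degree. By [18], bit flipping recovers any error of weight at most $\gamma k/4$ from its syndrome in time $k\cdot\mathrm{poly}(\ell)$.

Suppose the message qubits suffer the error $\mathsf X^v\mathsf Z^{v'}$. Undoing the outer encoder leaves this error on the message and puts the check registers in the state $|\mathsf Hv\rangle|\mathsf Hv'\rangle$. Decoding therefore succeeds unless more than $\gamma m/4$ chains fail. By the Chernoff bound, that event has probability at most $2^{-\gamma m/4}$.

*Totals.* The auxiliary link carries $m|\mathcal A|+32k/\ell\le33aNm$ qubits, which we pad to exactly $33aNm$. The scheme uses the channel at most $m\ell N(1+33C_0\delta)\le n$ times. For $n\ge\ell N/\delta$, using $I_c\le a$,

$$\frac kn\ge(I_c-\delta)(1-34C_0\delta)\ge I_c-\frac\Delta2,\qquad p_{err}\le2^{-\gamma m/4}+2^{-33aNm/C_0}.$$

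The complexity is $n\cdot\mathrm{poly}(N,d,\ell,C_0)$. The quantities $N$, $\ell$, $1/\gamma$ and $n/m$ are bounded by absolute polynomials in $C_0d/\Delta$. This gives the stated bounds with $C=\mathcal O(C_0d)$.

Finally, $p_{err}$ is an average over the shared bits. Fix a value at which it is no larger than this average, and build that value into both circuits. ∎

### 3.6. Optical channels

*Proof of Corollary 1.* Truncate the thermal input to its lowest $d$ Fock levels, with $d$ a power of two. Let the receiver test whether the output has fewer than $d$ photons, and replace it by the vacuum if not.

By Markov's inequality and gentle measurement, the joint state of reference and output changes by $\mathcal O(d^{-1/2})$ in trace distance. Its mean photon number stays bounded. For one or two modes of bounded energy, a trace distance $\varepsilon$ changes the entropy by $\mathcal O(\varepsilon\log(1/\varepsilon))$ [23, Lemma 15]. Hence some $d=\mathcal O(\Delta^{-3})$ loses at most $\Delta/2$ of coherent information.

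Build the auxiliary link from one fixed truncation with positive coherent information, so that $C_0$ does not depend on $\Delta$. The proof of Theorem 1, with gap $\Delta/2$, then gives bounds polynomial in $1/\Delta$.

It remains to bound the energy. Averaged over the twirl, each polar block sends Fock states distributed according to $\tilde p$, which is within $aN^{-3}$ of $p$. The auxiliary link uses an $\mathcal O(\delta)$ fraction of the modes, each with bounded photon number. With sufficiently fine rounding of $p$, the mean photon number per mode is thus at most $\bar n+\mathcal O(\delta)$.

Since $1/(1+\delta)+\delta/4<1$, Markov's inequality gives a value of the shared bits at which the energy is at most $1+\delta$ times its mean and $p_{err}$ is at most $4/\delta$ times its mean. Decreasing $\delta$ by a constant factor and increasing $C$ and $\kappa$ completes the proof. ∎

## 4. Conclusions

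We showed that the successive cancellation measurements of polar codes can be performed by polynomial-size circuits for arbitrary output states. With the proposed concatenation, this gives unassisted codes for every finite-dimensional channel and for thermal-noise optical channels. Their error is exponentially small, and their complexity is linear in the block length and polynomial in the inverse gap to the coherent information.

The result has three limitations. The exponent $\kappa$ given by the proof is very large, so specialized decoders such as [3], [10] remain far cheaper where they apply. The circuits are explicit once the index sets, expander graphs, auxiliary code and fixed random bits are given, but we do not give a deterministic efficient procedure for choosing these. Finally, the polynomial dependence concerns the coherent information of a fixed tensor power. It is a polynomial gap to the quantum capacity whenever some finite power attains that capacity, as for degradable channels.
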